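\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{xspace}
\usepackage{hyperref}

\newcommand{\mso}{\textsc{mso}\xspace}
\newcommand{\set}[1]{\{#1\}}
\newcommand{\field}{\mathbb F}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\Hh}{\mathcal H}
\newcommand{\zero}{\mathsf{zero}}
\newcommand{\para}{\mathsf{parallel}}
\newcommand{\bal}{\mathsf{balanced}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{Representing matroids by \mso transductions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The matroid of a matrix remembers only which sets of columns are independent. We show that, over a finite field, monadic second-order logic with modulo counting can rebuild the matrix from this information: a single \mso transduction maps every matroid to exactly its representations. There is no assumption on width or connectivity, and the field can be replaced by any finite ring. This answers a question of Boja\'nczyk. It also shows that quantification over representations can be eliminated from \mso, and that a matroid with $n$ elements has only $2^{O(n)}$ representations over a fixed finite ring.
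\end{abstract}

\section{Introduction}

The subject of this paper is the gap between a matrix and its matroid, as measured by logic. There are two ways of giving a matrix over a finite field to a formula of monadic second-order logic (\mso). The formula can be told all linear dependencies between the columns, with their coefficients; this is the \emph{null representation}. Or it can be told only which sets of columns are independent; this is the \emph{independence representation}. The first is essentially a graph with coloured edges, and so the theory of \mso on graphs~\cite{CE12} applies to it. The second is what matroid theory studies, and it is the standard choice in the logic of matroids~\cite{Hli03,MNW18,JMMT24}.

Boja\'nczyk~\cite{Boj23} proposed to compare classes of structures using \mso encodings, which are \mso transductions that can be undone by other \mso transductions. He conjectured that all classes of bounded width encode in trees; for graphs, this has since been proved by Siebertz~\cite{Sie26}. For matroids, with no bound on the width, he showed that the null representation over a finite field is equivalent to binary relations, and that it encodes in the independence representation. He left open whether there is an encoding in the opposite direction~\cite[Section 6]{Boj23}. The natural way to get one is to find, inside the logic, a matrix for a given matroid.

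It is not clear that this should be possible. A transduction can guess a constant number of bits per element, while a matrix has a quadratic number of entries. Almost all entries must therefore be deduced from the matroid, by one fixed formula. Over the two-element field this is easy, because it is enough to know which entries are nonzero. Over larger fields, the entries need not even be determined. Ternary matroids are uniquely representable up to scaling~\cite{BL76}, and 3-connected matroids have boundedly many representations over the fields with four and five elements~\cite{Kah88,OVW96}, but the bound fails for every larger field~\cite{OVW96}. Geelen and Whittle~\cite{GW13} recover a bound for 4-connected matroids over prime fields. None of these results comes with a formula for the entries. When the width is bounded one can work along a decomposition, as Kr\'al'~\cite{Kra07} does to compute representations. Decompositions of representable matroids of bounded path-width can be defined in the independence representation, as shown by Campbell, Guillon, Kant\'e, Kim and Oum~\cite{CGKKO25}.

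Our main result needs neither connectivity nor bounded width. As in~\cite{Boj23}, the logic \mso always includes modulo counting.
\begin{description}
\item[Representations (Theorem~\ref{thm:main}).] For every finite ring $R$, there is an \mso transduction that inputs a matroid, and whose outputs are exactly the representations of this matroid over $R$.
\end{description}
Fields are the main case. Other rings cover simultaneous representations over several fields, as well as multilinear representations, where each element is a subspace of a fixed dimension. The theorem has the following consequence.
\begin{description}
\item[Quantifier elimination (Corollary~\ref{cor:elimination}).] If a property of matrices over $R$ is definable in \mso, then so is the property of matroids ``some representation over $R$ has this property''.
\end{description}
Thus, for properties that depend only on the matroid, access to the coefficients adds no expressive power. A special case is that representability over $R$ is described by one \mso axiom. For fields, the existence of such an axiom, even without counting, is a known consequence of Rota's conjecture, whose proof was announced by Geelen, Gerards and Whittle~\cite{GGW14}; see Mayhew, Newman and Whittle~\cite{MNW18}, who also show that there is no axiom without counting for any infinite field. Our axiom does not depend on Rota's conjecture, it can be computed from $R$, and it exists for all finite rings. More importantly, a list of excluded minors says only that a representation exists, while the theorem lets a formula use it. This is what is needed for the question about encodings.
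\begin{description}
\item[Encodings (Corollary~\ref{cor:encodings} and Theorem~\ref{thm:general}).] Under the independence representation, the matroids representable over a finite field are equivalent to binary relations, and general matroids are equivalent to hypergraphs.
\end{description}
The second part is much easier, and answers another question from~\cite[Section 6]{Boj23}. Finally, the proof of the main theorem gives a statement that does not mention logic.
\begin{description}
\item[Few representations (Theorem~\ref{thm:counting}).] A matroid with $n$ elements has at most $(q-1)^{(q-1)^2n}$ representations, up to scaling, over a ring with $q$ elements.
\end{description}
We are not aware of an earlier single-exponential bound that holds for all matroids over every finite field. The bound depends on the fact that we are dealing with matroids: for arrangements of subspaces of dimension at most two, already over the two-element field, the number can be $2^{\Omega(n^2)}$, and the main theorem fails (Example~\ref{ex:arrangements}).

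The proof has three steps. We first define a spanning forest in the fundamental graph of the matroid, using the path argument of Gy\'arf\'as~\cite{Gya87}, and we scale the matrix along this forest in the classical way~\cite{BL76}. Next, and this is the main step, we select a constant number of entries per element, called anchors, which determine all other entries. The other entries are given by a recursion of unbounded depth, which \mso would normally be unable to evaluate. The last step is to observe that this recursion never leaves the row or column in which it starts. A row can be guessed by a bounded number of set quantifiers, and then checked.

\section{Matroids as structures}
\label{sec:structures}

We use the conventions of~\cite{Boj23}. Structures are finite, and their relations may take sets as arguments. An \emph{\mso transduction} is a composition of operations of four kinds: guessing a colouring with a fixed number of colours, taking a fixed number of copies, discarding structures that violate a sentence, and redefining the universe and the relations by formulas. The domain of a transduction is definable by a sentence that can be computed from it, and an input with $n$ elements has $2^{O(n)}$ outputs up to isomorphism. An \emph{\mso encoding} is a transduction for which there is a second transduction, the decoding, such that their composition is the identity. Two classes are \emph{equivalent} if each one encodes in the other.

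For matroid terminology, see~\cite{Oxl11}. A matroid $M$ with ground set $E$ is seen as a structure with universe $E$ and one relation, which selects the independent sets. Bases, circuits, the closure $\cl$ and the dual $M^*$ are all definable in this structure.

\subparagraph*{Representations.}
A \emph{ring} has an identity $1 \neq 0$, and need not be commutative. Elements of $R^E$ are called \emph{words}, and the \emph{support} of a word is the set of coordinates where it is nonzero. We describe a representation by its linear dependencies, as in the chain groups of Pendavingh and van Zwam~\cite{PvZ13}.

\begin{definition}\label{def:representation}
A \emph{representation} of $M$ over $R$ is a right submodule $C \subseteq R^E$ such that:
\begin{enumerate}
\item[(R1)] no nonzero word in $C$ has independent support; and
\item[(R2)] for every circuit $Z$ and $e \in Z$, some $w \in C$ has $w_e=1$ and support contained in $Z$.
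\end{enumerate}
\end{definition}

\begin{example}[Fields and other rings]
If $R$ is a field, then a representation is the kernel of a matrix whose columns represent $M$ in the usual sense. A representation over a product $R_1 \times R_2$ is a pair of representations, one over each factor. Representations over the ring of $k\times k$ matrices over a field are the multilinear representations of dimension $k$~\cite{PvZ13}. They can exist for matroids that are not representable over any field, such as the non-Pappus matroid~\cite{SA98}.
\end{example}

If $R$ is finite, then a word is described by a tuple of disjoint sets, one for each nonzero element of $R$. We view $C$ as the structure with universe $E$ and one relation, which selects the tuples that describe words in $C$. This is the null representation of~\cite{Boj23}, with the coefficients made explicit. The matroid is definable in it, since a set is dependent exactly when it contains the support of a nonzero word in $C$. In other words, there is a transduction that forgets the representation. Our main result is that its converse is a transduction too.

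\begin{theorem}\label{thm:main}
For every finite ring $R$ one can compute an \mso transduction that inputs a matroid, and outputs exactly its representations over $R$.
\end{theorem}

Until the end of Section~\ref{sec:transduction}, fix a finite ring $R$ with $q$ elements. A relation is called \emph{definable with parameters} if it is defined, after a suitable colouring of the structure, by a formula that depends only on $R$; the number of colours also depends only on $R$. Formulas can quantify over functions $f : E \to R$. They can also evaluate sums $\sum_{y \in Y} f(y)$, since such a sum depends only on the sizes of the sets $Y \cap f^{-1}(a)$ modulo $q$.

\subparagraph*{Fundamental matrices.}
Let $B$ be a basis of $M$. The \emph{fundamental graph} is the bipartite graph on $E$ in which $b \in B$ is adjacent to $e \notin B$ if $b$ belongs to the unique circuit in $B \cup \set e$. It is definable using $B$ as a parameter, and it is also the fundamental graph of $M^*$ for the basis $E \setminus B$. The following facts are standard; we prove them in Appendix~\ref{ap:rings}.

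\begin{lemma}\label{lem:basic}
Let $C$ be a representation of $M$ over $R$, and let $B$ be a basis.
\begin{enumerate}
\item \label{it:closure} Let $e \notin Z$. If $e \in \cl(Z)$, then some $w \in C$ with support in $Z \cup \set e$ has $w_e=1$. Conversely, if some such word has $w_e \ne 0$, then $e \in \cl(Z)$.
\item \label{it:matrix} There is a unique matrix $A$, called the \emph{matrix of $C$}, such that
\[
w \in C \quad\text{iff}\quad w_b = \sum_{e \notin B} A(b,e)\, w_e \text{ for all $b \in B$.}
\]
The entry $A(b,e)$ is a unit if $b$ and $e$ are adjacent in the fundamental graph, and it is zero otherwise.
\item \label{it:dual} The matrix $-A^T$ is the matrix of a representation of $M^*$ over the opposite ring $R^{\mathrm{op}}$, for the basis $E \setminus B$.
\end{enumerate}
\end{lemma}

Given a unit $\gamma_e$ for every $e \in E$, one can \emph{scale} a representation, by replacing every word $(w_e)_e$ with $(\gamma_e w_e)_e$. The result is again a representation, and its matrix has entries $\gamma_b A(b,e) \gamma_e^{-1}$.

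\section{Definable forests}
\label{sec:forests}

In this section, we define a spanning forest in the fundamental graph. The edges of this graph are not elements of the structure, and so we cannot simply guess the forest. We use the following tool, which makes many choices at the same time. In its statement, a hypergraph is an indexed family of sets of vertices, possibly with repetitions. The formula may quantify over vertices, sets of vertices, and single hyperedges.

\begin{lemma}\label{lem:choice}
There is an \mso formula with the following property. In every hypergraph with nonempty hyperedges, the vertices can be coloured with three colours, and the hyperedges with two colours, so that the formula selects exactly one vertex from each hyperedge.
\end{lemma}

The proof, given in Appendix~\ref{ap:choice}, is a form of depth-first search. Depth-first search was used for a similar purpose by Courcelle~\cite{Cou95}, to orient graphs and hypergraphs of bounded rank.

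The forests that we need are those produced by the path argument of Gy\'arf\'as~\cite{Gya87}, when it is continued in all components at once. Decompositions of this kind have been used to study first-order transductions, see~\cite{OPS}. We write $p(v)$ for the parent of a vertex $v$ in a rooted forest.

\begin{definition}\label{def:forest}
Consider a rooted spanning forest of a graph. A \emph{back neighbour} of a vertex $v$ is a neighbour $t \neq p(v)$ such that $p(t)$ is a proper ancestor of $v$. The forest is a \emph{Gy\'arf\'as forest} if:
\begin{enumerate}
\item for every vertex, the path from its root to this vertex is an induced path of the graph; and
\item for every edge that is not in the forest, one endpoint is a back neighbour of the other.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:forest}
Every graph has a Gy\'arf\'as forest whose parent function is definable with parameters.
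\end{lemma}

\begin{proof}
Choose a root in each connected component. We define by induction a family of connected sets of vertices, called \emph{cells}. Each cell $K$ has a \emph{hub}, which is a vertex outside $K$ that has a neighbour in $K$. The \emph{bag} of $K$, denoted by $\beta(K)$, is the set of neighbours of the hub in $K$.

The first cells are the components that arise after removing the roots, and the hub of such a cell is the adjacent root. If $K$ is a cell, then every component $K'$ of $K \setminus \beta(K)$ is also a cell. To choose the hubs of these components, consider the hypergraph $\Hh_K$ whose vertices are $\beta(K)$, and which has one hyperedge for each component $K'$, consisting of the vertices of $\beta(K)$ with a neighbour in $K'$. The hyperedges are nonempty because $K$ is connected. Colour $\Hh_K$ according to Lemma~\ref{lem:choice}, and let the hub of $K'$ be the vertex selected from its hyperedge.

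Every vertex that is not a root belongs to exactly one bag, and its parent is defined to be the hub of the corresponding cell. By induction on the size of a cell, all its vertices are proper descendants of its hub.

Let $z_0,\ldots,z_d$ be a path in the forest that begins in a root, and let $K_j$ be the cell whose bag contains $z_j$, for $j \geq 1$. The hub of $K_j$ is $z_{j-1}$, and $K_{j+1}$ is contained in $K_j \setminus \beta(K_j)$. Hence $z_{j-1}$ is not adjacent to $z_{j+1},\ldots,z_d$, and the path is induced. Next, consider an edge $tv$ outside the forest, where the depth of $t$ is at most that of $v$. Since all neighbours of a root are its children, $t$ is in the bag of some cell $K$. Every neighbour of $K$ outside $K$ is a root, or belongs to the bag of a cell that strictly contains $K$, and so it has smaller depth than $t$. Therefore $v \in K$, and $p(t)$ is a proper ancestor of $v$. This shows that we have a Gy\'arf\'as forest.

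It remains to define it. One parameter marks the roots. The vertex colours of all hypergraphs $\Hh_K$ can be stored together, because the bags are disjoint. To store the hyperedge colours, we use a set $W$ such that the parity of $|K' \cap W|$ is the colour of the hyperedge for $K'$. Such a set can be built by going from smaller cells to larger ones, because the bag of a cell is nonempty, and it is disjoint from the cells strictly contained in that cell.

Given a vertex $u$ that is not a root, the formula guesses an induced path $z_0,\ldots,z_d$ from a root to $u$. The order on an induced path is definable. For $j \in \set{1,\ldots,d}$, let $K_j$ be the component of $u$ in the graph obtained by removing $z_0$ and all neighbours of $z_0,\ldots,z_{j-2}$. (The vertex $u$ is not removed, since the path is induced.) The formula treats $K_j$ as a cell with hub $z_{j-1}$, and checks, for all $j<d$, that $z_j$ is the vertex selected for $K_{j+1}$ in $\Hh_{K_j}$. This is an \mso condition, since hyperedges are represented by sets of vertices, and their colours are read from $W$ by counting modulo two. The true path to $u$ passes the check. Conversely, if a path passes it, then by induction on $j$ each $K_j$ is indeed a cell with hub $z_{j-1}$. In particular $u \in \beta(K_d)$, and so $z_{d-1}$ is the parent of $u$.
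\end{proof}

\section{Anchors}
\label{sec:anchors}

This section contains the main step of the proof. Fix a matroid $M$, a basis $B$, and a Gy\'arf\'as forest of the fundamental graph. Call a representation \emph{normal} if its matrix has the following entries on the edges of the forest: the edge from a vertex $u$ to its parent has entry $1$ if $u \in B$, and entry $-1$ if $u \notin B$. Every representation can be scaled to a normal one, by choosing the units $\gamma_u$ from the roots downwards. If $A$ is normal for $M$, then $-A^T$ is normal for $M^*$.

The remaining nonzero entries correspond to pairs that consist of a vertex $v$ and one of its back neighbours. We will select at most $(q-1)^2$ back neighbours of $v$, whose entries determine the others. The selection will use only the matroid, and not the representation. We describe it for $v \notin B$. For $v \in B$ it is the same, with $M,B,R,A$ replaced by $M^*,E \setminus B,R^{\mathrm{op}},-A^T$.

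\subparagraph*{The path to a vertex.}
Fix $v \notin B$. Let $y_1,\ldots,y_d$ be the proper ancestors of $v$ that are not in $B$, listed from the root downwards. For $j<d$, let $x_j \in B$ be the vertex between $y_j$ and $y_{j+1}$ on the path to $v$. A back neighbour $t$ of $v$ belongs to $B$, and it is not on this path, since the path is induced. Its parent is one of the vertices $y_j$. We call this index $j$ the \emph{hook} of $t$, and denote it by $h(t)$.

Let $A$ be the matrix of a normal representation, and look only at the columns $y_1,\ldots,y_d,v$. Because paths from the root are induced:
\begin{itemize}
\item the row $x_j$ has $1$ in column $y_j$, has $-1$ in column $y_{j+1}$, and is zero elsewhere;
\item the row of a back neighbour $t$ has $1$ in column $y_{h(t)}$, and is zero in the columns $y_j$ with $j<h(t)$.
\end{itemize}
We know nothing about the later entries in row $t$. We will work with their partial sums
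\[
S(t,\ell) = A(t,y_1) + \cdots + A(t,y_\ell).
\]
Note that $S(t,\ell)=0$ for $\ell<h(t)$, and that $S(t,h(t))=1$.

\subparagraph*{Three tests.}
For $Y \subseteq E \setminus B$ and $X \subseteq B$, write
\[
\langle Y \mid X \rangle = \cl(Y \cup (B \setminus X)).
\]
Let $s \neq t$ be back neighbours of $v$, and let $\ell \in \set{1,\ldots,d}$. Let $T$ be a nonempty set of back neighbours, let $J$ be the set of their hooks, and let $L = \max J$. Consider the following conditions:
\begin{align*}
\zero(t,\ell) : \quad & y_\ell \in \langle y_1,\ldots,y_{\ell-1} \mid t,x_1,\ldots,x_{\ell-1} \rangle, \\
\para(s,t,\ell) : \quad & v \in \langle y_1,\ldots,y_\ell \mid s,t,x_1,\ldots,x_{\ell-1} \rangle, \\
\bal(T) : \quad & v \in \langle y_2,\ldots,y_L \mid T \cup \set{x_j : j<L \text{ and } j \notin J} \rangle.
\end{align*}
Call $T$ \emph{diagonal} if $\zero(t,h(s))$ holds for all distinct $s,t \in T$. All of these conditions speak only about the matroid and the forest. The following lemma says what they mean for the matrix.

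\begin{lemma}\label{lem:tests}
For every normal representation:
\begin{enumerate}
\item \label{it:zero} $\zero(t,\ell)$ holds iff $S(t,\ell)=0$. If $S(t,\ell)$ is nonzero, then it is a unit.
\item \label{it:parallel} $\para(s,t,\ell)$ holds iff both $S(s,\ell)$ and $S(t,\ell)$ are units, and
\[
S(s,\ell)^{-1} A(s,v) = S(t,\ell)^{-1} A(t,v).
\]
\item \label{it:balanced} If $T$ is diagonal, then $\bal(T)$ holds iff $\sum_{t \in T} A(t,v) = 0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By items~\ref{it:closure} and~\ref{it:matrix} of Lemma~\ref{lem:basic}, an element $e \notin B \cup Y$ belongs to $\langle Y \mid X\rangle$ iff some function $\lambda : Y \cup \set e \to R$ with $\lambda(e)=1$ satisfies
\[
\sum_{y \in Y \cup \set e} A(b,y)\,\lambda(y) = 0 \qquad \text{for all $b \in X$.}
\]
The requirement $\lambda(e)=1$ can be replaced by $\lambda(e)=-1$, or by $\lambda(e) \neq 0$. Write $\lambda_j$ for $\lambda(y_j)$. In all three tests, the equation for a row $x_j$ says that $\lambda_j = \lambda_{j+1}$.

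In the first test, $\lambda_1,\ldots,\lambda_\ell$ must therefore have a common value $\mu$, and the equation for $t$ becomes $S(t,\ell)\mu=0$. Hence the test holds iff $S(t,\ell)=0$, and also iff $S(t,\ell)\mu=0$ for some $\mu \neq 0$. It follows that multiplication on the left by a nonzero $S(t,\ell)$ is injective. In a finite ring, such an element is a unit.

In the second test, take $\lambda(v)=-1$. Again $\lambda_1,\ldots,\lambda_\ell$ have a common value $\mu$, and the remaining equations are
\[
S(s,\ell)\mu = A(s,v) \qquad\text{and}\qquad S(t,\ell)\mu = A(t,v).
\]
The right-hand sides are nonzero. So if there is a solution, then both partial sums are units by item~\ref{it:zero}, and item~\ref{it:parallel} follows.

In the third test, take $\lambda(v)=-1$. The hooks in a diagonal set are distinct, since $S(t,h(t))=1$. Put $\lambda_1=\lambda_{L+1}=0$, and change variables to
\[
\mu_j = \lambda_j - \lambda_{j+1} \qquad \text{for $j \in \set{1,\ldots,L}$.}
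\]
This identifies the tuples $(\lambda_2,\ldots,\lambda_L)$ with the tuples $(\mu_1,\ldots,\mu_L)$ that have sum zero. The equations for the rows $x_j$ say that $\mu_j=0$ for $j \notin J$. Given this, the equation for $t \in T$ is
\[
A(t,v) = \sum_{j \le L} A(t,y_j)\lambda_j = \sum_{\ell \le L} S(t,\ell)\mu_\ell = \mu_{h(t)},
\]
where the last equality uses that $T$ is diagonal. So the equations prescribe all values $\mu_j$, and they have a solution iff the prescribed values have sum zero.
\end{proof}

\subparagraph*{Selecting the anchors.}
Let $U$ be a set of back neighbours of $v$. We say that a back neighbour $t \notin U$ is \emph{explained} by $U$ in each of the following two cases. In both of them, Lemma~\ref{lem:tests} gives an equation for the entry of $t$, which is valid in every normal representation.
\begin{itemize}
\item There are $s,s' \in U$, possibly equal, such that $\para(s,t,h(s'))$. Then
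\begin{align}\label{eq:parallel}
A(t,v) = S(t,h(s')) \cdot S(s,h(s'))^{-1} \cdot A(s,v).
\end{align}
\item There is $T \subseteq U$ such that $T \cup \set t$ is diagonal and $\bal(T \cup \set t)$. Then
\begin{align}\label{eq:balanced}
A(t,v) = - \sum_{s \in T} A(s,v).
\end{align}
\end{itemize}

\begin{definition}[Anchors]\label{def:anchors}
A \emph{list of anchors} for $v$ is a sequence $t_1,\ldots,t_m$ obtained as follows. Suppose that $t_1,\ldots,t_{k-1}$ have been chosen. Consider the back neighbours of $v$ that have not been chosen, and are not explained by $\set{t_1,\ldots,t_{k-1}}$. If there are none, stop. Otherwise, choose as $t_k$ any one of them whose hook is as large as possible.
\end{definition}

When the procedure stops, every back neighbour is an anchor or is explained by the anchors. The point of the definition is that it stops quickly.

\begin{lemma}\label{lem:few-anchors}
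If $M$ is representable over $R$, then every list of anchors has length at most $(q-1)^2$.
\end{lemma}

\begin{proof}
Fix a normal representation and a list $t_1,\ldots,t_m$. An element that is explained by a set is also explained by larger sets, and so
\[
h(t_1) \ge h(t_2) \ge \cdots \ge h(t_m).
\]
Say that an index $a$ \emph{covers} an index $b \ge a$ if $S(t_b,h(t_a)) \neq 0$. Every index covers itself. If $a$ covers $b$, then
\[
S(t_b,h(t_a))^{-1} A(t_b,v)
\]
is a unit. For a fixed $a$, these units are pairwise distinct. Indeed, if $b<c$ gave the same unit, then we would have $\para(t_b,t_c,h(t_a))$ with $a \le b<c$, and $t_c$ would be explained by earlier anchors. Hence each index covers at most $q-1$ indices.

Repeatedly select the smallest remaining index, and remove all indices that it covers. This selects a set $T$ of at least $m/(q-1)$ anchors. We claim that $T$ is diagonal. Let $t_a,t_b \in T$ with $a<b$. By construction, $S(t_b,h(t_a))=0$. In particular the two hooks are different, so $h(t_b)<h(t_a)$, and therefore also $S(t_a,h(t_b))=0$.

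Suppose that $T$ has at least $q$ elements. Among the $q+1$ partial sums of the first $q$ entries $A(t,v)$ with $t \in T$, two must be equal. Hence some nonempty $T' \subseteq T$ satisfies $\sum_{t \in T'} A(t,v)=0$. The set $T'$ is diagonal, and it satisfies $\bal(T')$ by Lemma~\ref{lem:tests}. So its last anchor is explained by the earlier ones, a contradiction. Therefore $m/(q-1) \le |T| \le q-1$.
\end{proof}

\section{The transduction}
\label{sec:transduction}

We now put the two previous sections together. Suppose that $M$ is representable over $R$. Fix a basis $B$, and take the forest from Lemma~\ref{lem:forest}.

\begin{lemma}\label{lem:define-anchors}
One can choose a list of anchors for every vertex so that, for each $k \le (q-1)^2$, the partial function which maps a vertex to its $k$-th anchor is definable with parameters.
\end{lemma}

\begin{proof}
Use induction on $k$. An index $\ell$ on the path to $v$ is represented by the vertex $y_\ell$, and indices are compared using the ancestor relation. The three tests are then \mso formulas, which use $M$ if $v \notin B$ and $M^*$ if $v \in B$. So if the first $k-1$ anchors are definable, then so is the relation ``$t$ is a legal choice for the $k$-th anchor of $v$''. View this relation as a hypergraph, with one hyperedge for each $v$ that has a legal choice, and apply Lemma~\ref{lem:choice}. The colour of the hyperedge for $v$ is stored in $v$.
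\end{proof}

By Lemma~\ref{lem:few-anchors}, no vertex has any further anchors.

\begin{lemma}\label{lem:define-matrix}
For every normal representation of $M$, the relations ``$A(b,e)=a$'', for $a \in R$, are definable with parameters.
\end{lemma}

\begin{proof}
Apart from the parameters for the basis, the forest and the anchors, we store in each vertex $v \notin B$ the values
\[
A(s,v) \qquad\text{and}\qquad S(s,h(s')) \qquad \text{for all anchors $s,s'$ of $v$,}
\]
indexed by the positions of $s$ and $s'$ in the list. In the vertices of $B$, we store the corresponding values for $-A^T$. This needs a bounded number of colours.

Entries for non-edges are zero, and entries for forest edges are given by normality. By the second condition in Definition~\ref{def:forest} and by duality, it remains to define $A(t,v)$ where $t \in B$ is a back neighbour of $v \notin B$.

Fix $t \in B$, and let $D$ be the set of vertices that have $t$ as a back neighbour. Call a function $f : E \setminus B \to R$ \emph{consistent} if it is zero on the non-neighbours of $t$, it is $1$ on the parent of $t$, and for every $v \in D$ at least one of the following holds:
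\begin{enumerate}
\item $t$ is an anchor of $v$, and $f(v)$ is the stored value of $A(t,v)$;
\item there are anchors $s,s'$ of $v$ with $\para(s,t,h(s'))$, and
\[
f(v) = \big(f(y_1) + \cdots + f(y_{h(s')})\big) \cdot S(s,h(s'))^{-1} \cdot A(s,v),
\]
where $y_1,y_2,\ldots$ are taken on the path to $v$;
\item there is a set $T$ of anchors of $v$, not containing $t$, such that $T \cup \set t$ is diagonal, $\bal(T \cup \set t)$ holds, and $f(v) = -\sum_{s \in T} A(s,v)$.
\end{enumerate}
All entries and partial sums of $A$ that appear here are stored in $v$. Therefore, consistency is an \mso property of $t$ and $f$.

The row $A(t,\cdot)$ is consistent, by the definition of anchors and by~\eqref{eq:parallel} and~\eqref{eq:balanced}. We claim that every consistent $f$ agrees with this row on all $v \in D$, and we prove it by induction on the depth of $v$. In the first case the claim is immediate, and in the third case it follows from~\eqref{eq:balanced}. In the second case it follows from~\eqref{eq:parallel}, once we know that $f(y_j)=A(t,y_j)$ for all $j$. This is clear if $y_j$ is the parent of $t$, or is not adjacent to $t$. Otherwise $j>h(t)$, and so $p(t)$ is a proper ancestor of $y_j$. Also $t \ne p(y_j)$, since $t$ is not on the path to $v$. Hence $y_j \in D$, and the induction assumption applies.

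So, for $v \in D$, we have $A(t,v)=a$ iff some consistent function maps $v$ to $a$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The transduction guesses a basis, the parameters for Lemma~\ref{lem:define-matrix}, and a unit $\gamma_e$ for every element $e$. It checks that the formulas from the lemma define some matrix $A$, i.e.~that they give exactly one value to each entry. Next, it defines the set of words
\[
C = \Big\{ w \in R^E : \gamma_b^{-1} w_b = \sum_{e \notin B} A(b,e)\, \gamma_e^{-1} w_e \text{ for all $b \in B$} \Big\}.
\]
Finally, it checks conditions (R1) and (R2), which are \mso sentences about the input matroid and $C$, and outputs $C$.

Whatever the guesses are, $C$ is a right submodule. Hence, by the last check, every output is a representation. Conversely, every representation is obtained by scaling a normal one, and so it is produced for suitable guesses. All formulas were constructed explicitly from $R$.
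\end{proof}

\section{Consequences}
\label{sec:consequences}

We begin with the consequences for logic.

\begin{corollary}\label{cor:elimination}
Given a finite ring $R$ and an \mso sentence $\varphi$ about null representations over $R$, one can compute an \mso sentence that is true in a matroid iff some representation of this matroid over $R$ satisfies $\varphi$.
\end{corollary}

\begin{proof}
Compose the transduction from Theorem~\ref{thm:main} with the one that discards structures violating $\varphi$, and take the sentence that defines the domain.
\end{proof}

\begin{example}
If $\varphi$ is always true, then we get an axiom for representability over $R$. The corollary also applies to properties that cannot be described by excluded minors. For instance, a representation over the ring $\field^{k}$ is a tuple of $k$ representations over $\field$, and a sentence can say that no two of them differ only by scaling. So for every finite field $\field$ and every $k$, the property ``the matroid has exactly $k$ representations over $\field$, up to scaling'' is definable in \mso.
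\end{example}

The next corollary answers the question from the introduction.

\begin{corollary}\label{cor:encodings}
For every finite field $\field$, the following classes are equivalent under \mso encodings:
\begin{enumerate}
\item matroids representable over $\field$, under the independence representation;
\item matroids represented over $\field$, under the null representation;
\item binary relations.
\end{enumerate}
\end{corollary}

\begin{proof}
It is shown in~\cite[Section 6]{Boj23} that the second and third classes are equivalent, and that the second one encodes in the first one. The transduction from Theorem~\ref{thm:main} is an encoding of the first class in the second one. Indeed, every input has at least one output, and forgetting the representation maps every output back to the input.
\end{proof}

\subparagraph*{The number of representations.}
Theorem~\ref{thm:main} implies that a matroid has $2^{O(n)}$ representations, since the transduction makes $O(n)$ binary guesses. The anchors give an explicit bound. They also give information about other fields, because they are selected without looking at any representation. The \emph{realization space} of a matroid over a field is the variety of its representations up to scaling; it can be identified with the set of normal matrices.

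\begin{theorem}\label{thm:counting}
Let $R$ be a ring with $q$ elements, and let $M$ be a matroid with $n$ elements.
\begin{enumerate}
\item Up to scaling, $M$ has at most $(q-1)^{(q-1)^2 n}$ representations over $R$.
\item For fixed $R$, they can be listed in time $2^{O(n)}$, given an independence oracle.
\item If $M$ is representable over $R$, then its realization space over every algebraically closed field has dimension at most $(q-1)^2 n$.
\end{enumerate}
\end{theorem}

\begin{proof}
Choose a basis, a Gy\'arf\'as forest, and a list of anchors for each vertex. By Lemma~\ref{lem:few-anchors}, if some list is longer than $(q-1)^2$, then there are no representations over $R$. Otherwise, at most $(q-1)^2n$ entries join a vertex to one of its anchors.

These entries determine a normal matrix. To see this, process the vertices $v$ in order of increasing depth, and compute the entries between $v$ and its back neighbours by~\eqref{eq:parallel} and~\eqref{eq:balanced}, or their duals. The partial sums in~\eqref{eq:parallel} have already been computed, because each of their terms is zero, or is a forest entry, or joins some $y_j$ to one of its back neighbours. The anchor entries are units, and so the first item follows.

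For the second item, try all values for the anchor entries, complete the matrix whenever the required inverses exist, and test (R1) and (R2) by going through all words and all sets.

For the third item, observe that Lemmas~\ref{lem:basic} and~\ref{lem:tests} use finiteness only to show that certain nonzero elements are units. They are therefore true over every field, and so are~\eqref{eq:parallel} and~\eqref{eq:balanced}, with the same anchors. Hence the projection of the realization space onto the anchor entries is injective, which bounds its dimension.
\end{proof}

Exponential dependence on $n$ is necessary in the first two items. For a field with $q \geq 4$ elements, the direct sum of $n/4$ copies of the four-point line has $(q-2)^{n/4}$ representations up to scaling. Exponentially many oracle calls are needed already to decide if a matroid is binary~\cite{Sey81}. The third item should be compared with the uniform matroid of rank $k$ on $2k$ elements, whose realization space has dimension $(k-1)^2$.

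\section{Beyond representable matroids}
\label{sec:beyond}

We finish by looking at two larger classes. The first one shows a limit of Theorem~\ref{thm:main}. In a multilinear representation, the dimension of every span is a multiple of the dimension of a single element. One could hope to drop this requirement, and to recover any arrangement of subspaces of bounded dimension from its rank function. This is not possible.

\begin{example}[Subspace arrangements]\label{ex:arrangements}
Let $\field$ be the two-element field. An arrangement of $n$ subspaces of dimension at most two is described by its space of dependencies $C \subseteq (\field^2)^n$. Its rank function is determined by the numbers of words in $C$ with support contained in $X$, for $X \subseteq \set{1,\ldots,n}$. We construct $2^{\Omega(n^2)}$ spaces for which these numbers are the same.

Let $d = \lfloor n/5 \rfloor$. There are $d \times n$ matrices $G$ and $H$ such that the supports of $G^Ta$ and $H^Tb$ intersect for all nonzero $a,b \in \field^d$. This is the usual argument for intersecting codes~\cite{CL85}: random matrices fail with probability at most $4^d(3/4)^n<1$. Both matrices have rank $d$. For a $d \times d$ matrix $\Phi$, put
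\[
C_\Phi = \set{ (G^Ta,\, y) : a \in \field^d,\ y \in \field^n,\ Hy = \Phi a },
\]
where a pair of vectors in $\field^n$ is viewed as a word in $(\field^2)^n$. Different matrices $\Phi$ give different spaces. If $a \ne 0$ and $X$ contains the support of $G^Ta$, then the columns of $H$ in $X$ span $\field^d$, since no nonzero $H^Tb$ vanishes on $X$. So the number of solutions to $Hy=\Phi a$ with support in $X$ does not depend on $\Phi$. The same is trivially true for $a=0$. Thus one rank function has $2^{d^2}$ representations, of which at least $2^{d^2}/n!$ are non-isomorphic. No \mso transduction has that many outputs.
\end{example}

\subparagraph*{General matroids.}
Every class of structures encodes in hypergraphs~\cite[Section 4]{Boj23}, where a hypergraph is now a structure with one relation on sets of vertices. The following theorem shows that matroids are equally general. Its proof uses the standard construction of spikes.

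\begin{theorem}\label{thm:general}
The class of all matroids is equivalent to the class of hypergraphs under \mso encodings.
\end{theorem}

\begin{proof}
Matroids are a special case of hypergraphs. For the other direction, consider a hypergraph with vertices $V$. Let $I$ be $V$ with four new indices added, one of which is called $\star$, and let $r=|I| \ge 5$. Call the pairs $\set{(i,0),(i,1)}$ with $i \in I$ \emph{legs}. For $X \subseteq V$, let $\tau(X)$ be the set that contains one element from each leg, namely $(i,1)$ if $i \in X$, or if $i=\star$ and $|X|$ is odd, and $(i,0)$ otherwise. Any two different sets $\tau(X)$ differ on at least two legs.

It follows that there is a matroid of rank $r$ on $I \times \set{0,1}$ whose non-spanning circuits are the unions of two legs, and the sets $\tau(X)$ where $X$ is a hyperedge. This is a spike with its tip deleted, see~\cite[Section 2.1]{Oxl11}. A set is independent iff either it contains no leg and is not $\tau(X)$ for a hyperedge $X$, or it contains exactly one leg and is disjoint from some other leg. Finally, add one element parallel to $(v,1)$ for each $v \in V$. The resulting matroid is produced by an \mso transduction, which takes the eight elements of the new legs from copies of one guessed vertex.

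The decoding takes as vertices the parallel classes of size two, guessing a representative for each. For every non-spanning circuit with at least five elements, it creates a hyperedge, which consists of the classes that meet this circuit. This gives back the original hypergraph.
\end{proof}

\appendix

\section{Representations over rings}
\label{ap:rings}

This appendix proves the three items of Lemma~\ref{lem:basic}.

\subparagraph*{Closure.}
If $e \in \cl(Z)$, then $Z \cup \set e$ contains a circuit through $e$, and we apply (R2). Conversely, let $w \in C$ have support in $Z \cup \set e$ and $w_e \ne 0$. Let $I$ be a maximal independent subset of $Z$. For each $z \in Z \setminus I$, the first implication gives a word $u^z \in C$ with support in $I \cup \set z$ and value $1$ at $z$. The word $w - \sum_z u^z w_z$ belongs to $C$, has support in $I \cup \set e$, and is nonzero at $e$. By (R1), the set $I \cup \set e$ is dependent, and so $e \in \cl(Z)$.

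\subparagraph*{The matrix.}
For $e \notin B$, let $Z_e$ be the circuit in $B \cup \set e$. Let $w^e \in C$ be a word with support in $Z_e$ and value $1$ at $e$, and put $A(b,e)=w^e_b$. For every $w \in C$, the word $w - \sum_{e \notin B} w^e w_e$ has support in $B$, and so it is zero. Hence $C$ consists exactly of the words that satisfy $w = \sum_{e \notin B} w^e w_e$, which is the condition in the lemma. The condition determines the words $w^e$, and so $A$ is unique.

If $b \notin Z_e$, then $A(b,e)=0$. If $b \in Z_e$ and $A(b,e)\mu=0$, then $w^e\mu$ has support in the independent set $Z_e \setminus \set b$, and its value at $e$ is $\mu$. Therefore $\mu=0$. So multiplication on the left by $A(b,e)$ is injective, and since $R$ is finite, $A(b,e)$ is a unit.

\subparagraph*{Duality.}
Let $C^\bot$ be the set of words $u$ such that $\sum_e u_e w_e=0$ for all $w \in C$. It is a left module over $R$, i.e.~a right module over $R^{\mathrm{op}}$. For every basis $B$, with corresponding matrix $A$, testing against the words $w^e$ shows that
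\[
u \in C^\bot \quad\text{iff}\quad u_e = -\sum_{b \in B} u_b\, A(b,e) \text{ for all $e \notin B$.}
\]
So it is enough to check (R1) and (R2) for $C^\bot$ and $M^*$. A set that is independent in $M^*$ is disjoint from some basis of $M$, and the displayed condition for this basis gives (R1). For (R2), let $Z$ be a circuit of $M^*$ and let $b \in Z$. Choose a basis $B$ of $M$ with $B \cap Z = \set b$. Then $Z$ consists of $b$ and its neighbours in the fundamental graph for $B$. Hence the word in $C^\bot$ that is $1$ at $b$, and zero on the rest of $B$, has support $Z$.

\section{Choosing from hyperedges}
\label{ap:choice}

This appendix proves Lemma~\ref{lem:choice}. We first assign to each hyperedge one of its vertices, called its \emph{owner}, and then we show that the owner is definable.

\subparagraph*{Owners.}
Call a nonempty family of hyperedges \emph{connected} if it cannot be split into two nonempty subfamilies with disjoint unions. The following procedure takes a connected family $\Hh$ and a vertex $x$ in its union. It marks $x$, and makes it the owner of all hyperedges in $\Hh$ that contain $x$. The remaining hyperedges split into maximal connected families $\Hh_1,\ldots,\Hh_r$, whose unions are pairwise disjoint and do not contain $x$. Since $\Hh$ is connected, the union of each $\Hh_i$ contains a vertex $x_i$ that lies in a hyperedge owned by $x$. The procedure makes $x_i$ a child of $x$, and calls itself on $\Hh_i$ and $x_i$.

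Run the procedure on each maximal connected family of hyperedges, with an arbitrary starting vertex. This gives a forest on the marked vertices, with the following properties.
\begin{enumerate}
\item[(a)] Every marked vertex in a hyperedge is in the subtree of its owner.
\item[(b)] Every marked vertex that is not a root lies in a hyperedge owned by its parent.
\end{enumerate}
Property (b) holds by construction. For (a), a hyperedge cannot contain a proper ancestor of its owner, since it would then have received an owner earlier. Nor can it contain a marked vertex that is incomparable with its owner, since different branches work with families that have disjoint unions.

Colour each marked vertex by the parity of its depth in this forest, and use the third colour for unmarked vertices. Give each hyperedge the colour of its owner.

\subparagraph*{The formula.}
Say that a marked vertex $x$ is \emph{ready} for a set $F$ if every hyperedge that contains $x$, and whose colour differs from that of $x$, intersects $F$. This condition is monotone in $F$. For a hyperedge $g$, let $F_g$ be the least set that contains every marked vertex outside $g$ which is ready for it. As a least fixed point, $F_g$ is definable in \mso. The formula selects the marked vertices of $g$ that are ready for $F_g$.

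Let $o$ be the owner of $g$, and let $G$ be the set of marked vertices outside the subtree of $o$. By (a), the set $G$ is disjoint from $g$. We make two observations.

First, a marked vertex $x$ is ready for every set that contains all its proper ancestors. Indeed, by (a), a hyperedge that contains $x$ is owned by $x$ or by a proper ancestor, and the former is impossible if the colours differ. Since $G$ is closed under ancestors, induction on the depth shows that $G \subseteq F_g$. The same observation shows that $o$ is ready for $G$.

Second, no proper descendant $x$ of $o$ is ready for $G$. Indeed, by (b), it lies in a hyperedge owned by its parent, whose colour differs from that of $x$. By (a), all marked vertices of this hyperedge are in the subtree of $o$, and so the hyperedge does not intersect $G$.

By the second observation, and because $o \in g$, every marked vertex outside $g$ that is ready for $G$ belongs to $G$. Therefore $F_g = G$. The marked vertices of $g$ are $o$ and some of its proper descendants, and only $o$ is ready for $G$. So the formula selects exactly the owner.

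\end{document}
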